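\documentclass[10pt,twocolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb}
\newcounter{num}
\newcommand{\claim}[2]{\smallskip\noindent\refstepcounter{num}%
\textbf{#1~\arabic{num}:}\label{#2}}
\newcommand{\pf}[1][Proof]{\smallskip\noindent\textbf{#1:} }
\newcommand{\done}{\hfill$\Box$\smallskip}

\begin{document}

\title{Long Codes Built from Caps: Distance Seven and Maximal
Recoverability over Almost Linear Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain two new families of long codes by building their locator sets from
caps. The first consists of linear ternary codes of length $n$ that correct
three errors and have redundancy at most
\[
3.94\log_3 n+O(1).
\]
The best coefficient known before, for linear or nonlinear codes, was the BCH
value $4$. The second consists of maximally recoverable codes with local groups
of size $r$, one parity per group, and three heavy parities. We prove that such
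codes with at least three groups exist over fields of size $n^{1+o(1)}$ if and
only if $r=n^{o(1)}$. Necessity is due to Gopi, Guruswami, and Yekhanin, who
proved sufficiency for $r=3$.
\end{abstract}

\section{Introduction}

\IEEEPARstart{W}{rite} $A(q,n,d)$ for the largest number of words in a $q$-ary
code with length $n$ and distance $d$. Yekhanin and Dumer~\cite{YD} asked for
the value of the \textit{redundancy coefficient}
\[
c(q,d)=\liminf_{n\rightarrow\infty}\frac{n-\log_q A(q,n,d)}{\log_q n}.
\]
For a prime power $q$, sphere packing and BCH codes give
\begin{equation}
\left\lfloor\frac{d-1}{2}\right\rfloor\leq c(q,d)\leq
\left\lceil\frac{(d-2)(q-1)}{q}\right\rceil. \label{Classical}
\end{equation}
The linear codes of~\cite{YD} have coefficient $d-3+1/(d-2)$. Recently,
Yekhanin~\cite{Y} constructed nonlinear codes that give
\begin{equation}
c(q,d)\leq d-3,\qquad d\geq4. \label{Nonlinear}
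\end{equation}
This determines $c(q,d)$ for $d\leq5$, so the first open case of error
correction is that of three errors over three symbols. There
both~(\ref{Classical}) and~(\ref{Nonlinear}) stop at $c(3,7)\leq4$.

Our first result goes below this value. A \textit{cap} is a subset of $F_q^m$
with no three points on an affine line.

\claim{Theorem}{Ternary} Let $0<\theta<1$ be such that $F_3^m$ contains a cap
of size at least $3^{\theta m}$ for all large $m$. Then there are linear
ternary codes of every large length $n$ with distance at least $7$ and
redundancy at most
\begin{equation}
\frac{3(3-\theta)}{1+\theta}\,\log_3 n+O(1). \label{New_bound}
\end{equation}

The coefficient in~(\ref{New_bound}) is less than $4$ when $\theta>5/7$. The
caps of Edel~\cite{Edel} allow $\theta=0.7248$ and give $c(3,7)<3.96$. The
recent caps of Lu~\cite{Lu} allow $\theta=0.73$ and give
\[
c(3,7)<3.94.
\]

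Our second result concerns an application of long codes of fixed distance to
data storage~\cite{GHJY}. Split $n=gr$ positions into $g$ groups of size
$r\geq2$. Consider a parity check matrix with $g+3$ rows. For $i\leq g$, the
support of row $i$ is the $i$-th group. The last three rows, called
\textit{heavy}, are arbitrary. The code is \textit{maximally recoverable} (MR)
if any $g+3$ columns that meet every group are linearly independent. Let
$Q(n,r)$ be the least size of a field over which such a code exists. Gopi,
Guruswami, and Yekhanin~\cite[Section~3]{GGY} proved that for $g\geq3$,
\begin{equation}
Q(n,r)\geq\left(\frac g2-1\right)\binom r2-4\geq\frac{nr}{24}-4.
\label{GGY_bound}
\end{equation}
Thus the field can have almost linear size only if $r=n^{o(1)}$. We show that
there is no other obstruction.

\claim{Theorem}{MR} For every $\varepsilon>0$ there exists $\eta>0$ such that
\[
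Q(n,r)\leq n^{1+\varepsilon}
\]
for all large $n$ and all divisors $r$ of $n$ with $2\leq r\leq n^{\eta}$.

\smallskip
Together with~(\ref{GGY_bound}), this gives

\claim{Corollary}{Threshold} Let $n\rightarrow\infty$, where $r$ divides $n$
and $2\leq r\leq n/3$. Then $Q(n,r)=n^{1+o(1)}$ if and only if $r=n^{o(1)}$.

\smallskip
These results fall short of answering the question of~\cite{YD}.
Theorem~\ref{Ternary} improves the bound on $c(q,d)$ for one pair $(q,d)$, and
we do not improve~(\ref{Nonlinear}) for general $d$.

Section~II surveys earlier bounds and names the ideas that we borrow.
Section~III describes both constructions and derives Theorems~\ref{Ternary}
and~\ref{MR} from two auxiliary statements, Theorems~\ref{Lines}
and~\ref{Caps}. Sections~IV and~V prove these statements. Section~VI lists open
problems.

\section{Previous work}

We begin with caps, which give linear codes of distance $4$. For large $q$, the
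algebraic constructions have about $q^{2m/3}$ points in dimension
$m$~\cite{EB}. For $q=3$, denser caps are known. For all large $m$, the space
$F_3^m$ has caps of size $2.2173^m$~\cite{Edel} and even $2.2304^m$~\cite{Lu}.
Ellenberg and Gijswijt~\cite{EG} proved the upper bound $O(2.756^m)$. Since
$2/3<5/7$, the algebraic caps would not suffice in Theorem~\ref{Ternary}.

For larger distances, the method of~\cite{YD} is to take a BCH code of distance
$d-1$ and show that each of its lightest words is supported on an affine line.
One short additional check then removes these words. In~\cite{Y}, that check is
replaced by a restriction on the locators. Our ternary codes follow the same
plan, with two differences. The lightest words are supported on \textit{pairs}
of lines, and our locator set is allowed to contain many lines, provided that
no two of them form such a pair. Excluding all lines would give the coefficient
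$3/\theta$, which exceeds $4$ for the known caps.

We now turn to MR codes. Gopalan, Huang, Jenkins, and Yekhanin~\cite{GHJY} took
heavy rows of the form $(v,v^2,v^4)$ and thereby reduced the problem to codes
of distance $4$. Using the codes of~\cite{YD}, they obtained
$Q(n,r)=O(n^{3/2})$ for fixed $r$, and noted that the caps of~\cite{EB} give a
slightly better exponent. For growing $r$, their method yields
$n^{3/2}r^{O(1)}$. The constructions of~\cite{CMST} and~\cite{GG} give
\[
Q(n,r)=O\bigl(\max(r,n/r)^3\bigr),
\]
which matches~(\ref{GGY_bound}) when $r$ is of order $\sqrt n$. For groups of
size three, the bound $Q(n,3)\leq n\exp(O(\sqrt{\log n}))$ is proved
in~\cite{GGY} by means of collinear triples on an elliptic curve. Function
fields were applied to MR codes, in a different way from ours, in~\cite{GJX}.

The proof of Theorem~\ref{MR} uses the reduction of~\cite{GHJY} and three other
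known ideas.
\begin{itemize}
\item Progression-free sets come from words of fixed composition, which lie on
a sphere. This goes back to Salem and Spencer~\cite{SS} and
Behrend~\cite{Behrend}.
\item Ratios in $F_p$ are lifted to real algebraic numbers, with $p$ chosen by
Chebotarev's theorem. This is due to Yekhanin~\cite{Y}, who applied it to a
fixed finite list of ratios. A related lifting of equations is used for MR
codes on grids in~\cite{Grid}.
\item Two constraints are met at the price of one by looking at the first and
the last block in which words differ. This is the method of Gargano,
K\"orner, and Vaccaro~\cite{GKV} for capacities of graph families.
\end{itemize}
These tools work over a field of constant size. To let $r$ grow as a power of
$n$, we impose the resulting constraint at many points of an algebraic curve.

\section{Code Constructions}

\subsection{Ternary codes of distance seven}

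Let $m$ be odd, and let $X=\{u_1,\ldots,u_n\}$ be a set of nonzero elements of
$F_{3^m}$. Define the ternary code $C(X)$ by the parity check matrix
\begin{equation}
\begin{pmatrix}
1&\ldots&1\\
u_1&\ldots&u_n\\
u_1^{-1}&\ldots&u_n^{-1}\\
u_1^{-2}&\ldots&u_n^{-2}
\end{pmatrix}. \label{Ternary_matrix}
\end{equation}
Its redundancy is at most $3m+1$. In this subsection, a \textit{line} is a set
$\ell=\{c,c+b,c-b\}$ with $b\neq0$. Equivalently, it is a set of three distinct
elements with zero sum. If $0\notin\ell$, put
\begin{equation}
\phi(\ell)=\sum_{u\in\ell}\frac1u=-\frac{b^2}{c^3-b^2c}. \label{Phi}
\end{equation}
The construction rests on the following description of the lightest words,
which is proved in Section~IV.

\claim{Theorem}{Lines} Suppose that the elements of $X$ are all squares or all
nonsquares. Then the support of any nonzero word of $C(X)$ of weight at most
$6$ is a union of two disjoint lines $\ell,\ell'$ with
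$\phi(\ell)=\phi(\ell')$.

\smallskip
So we need a large set on whose lines $\phi$ takes distinct values. We start
from a dense set with few lines and place it in the field at random.

\claim{Lemma}{Placement} Let $m\geq5$ be odd and $1\leq k\leq m/3$. Suppose
that $F_3^{m-k}$ contains a cap $K$ of size $3^{m-3k}$. Then there is a set $X$
of size at least $3^{m-2k-1}$ such that $C(X)$ has no nonzero word of weight at
most~$6$.

\pf Let $W=K\times F_3^k$, so that $|W|=3^{m-2k}$. A line in $W$ projects onto
a line or a point of $K$, and the first case is impossible. Hence $W$ contains
exactly $|W|(3^k-1)/6$ lines.

Choose an affine bijection $\psi:F_3^m\rightarrow F_{3^m}$ uniformly at random.
The lines of $\psi(W)$ are the images of the lines of $W$. Call two disjoint
lines of $W$ a \textit{bad pair} if their images avoid $0$ and have the same
value of $\phi$.

Parallel lines never form a bad pair. Indeed, let their images have direction
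$b$ and pass through $c$ and $c'$. If the values~(\ref{Phi}) agree, then
$(c-c')^3=b^2(c-c')$. Hence $c-c'\in\{0,b,-b\}$ and the lines coincide.

Now take two disjoint lines that are not parallel, and mark two points on each.
The four points are affinely independent. Fix the images of the first two. The
images $(c',c'+b')$ of the other two are then uniformly distributed over
$(3^m-3)(3^m-9)$ pairs. By~(\ref{Phi}), for every $b'\neq0$ at most three
elements $c'$ give a prescribed value of $\phi$. So the pair of lines is bad
with probability at most
\[
\frac{3\cdot3^m}{(3^m-3)(3^m-9)}\leq\frac{4}{3^m}.
\]
Consequently, for some $\psi$ the number of bad pairs is at most
\[
\frac12\left(\frac{|W|\,3^k}{6}\right)^2\frac{4}{3^m}=\frac{|W|}{18}.
\]

Delete from $\psi(W)$ the element $0$ and one point from the image of each bad
pair. Split the rest into squares and nonsquares, and let $X$ be the larger
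part. Since $|W|\geq9$,
\[
|X|\geq\frac12\left(\frac{17}{18}|W|-1\right)\geq\frac{|W|}{3}.
\]
No two disjoint lines of $X$ have the same value of $\phi$, so
Theorem~\ref{Lines} finishes the proof. \done

\pf[Proof of Theorem~\ref{Ternary}] For a large odd $m$, take
\[
k=\left\lceil\frac{1-\theta}{3-\theta}\,m\right\rceil.
\]
Then $0\leq m-3k\leq\theta(m-k)$. Subsets of caps are caps, so
Lemma~\ref{Placement} applies. It gives a set $X$ with
\[
\log_3|X|\geq\frac{1+\theta}{3-\theta}\,m-3.
\]
Given $n$, choose the least odd $m$ for which the right hand side is at least
$\log_3n$, and keep $n$ elements of $X$. The redundancy is at most $3m+1$,
which gives~(\ref{New_bound}). \done

\subsection{Maximally recoverable codes}

Here we use the following statement, which is proved in Section~V.

\claim{Theorem}{Caps} For every $\delta>0$ there are infinitely many primes $p$
with the following property. For some $R\geq1$, the space $F_p^R$ can be
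colored in at most $p^{\delta R}$ colors so that every color class is a cap.

\smallskip
We also need curves with many points. By~\cite{Curves}, there is an absolute
constant $c_0>0$ such that for every prime $p$ and every $\gamma\geq0$, some
smooth, projective, geometrically irreducible curve of genus $\gamma$ over
$F_p$ has at least $c_0\gamma\log p$ rational points.

Fix an integer $t\geq7$. Apply Theorem~\ref{Caps} with $\delta=1/t$, taking $p$
so large that $c_0\log p\geq t+8$. This gives $R$ and a coloring $\chi$ of
$F_p^R$. From now on $t$, $p$, and $R$ are constants, while the genus
$\gamma\geq3$ varies. Choose a curve of genus $\gamma$ with distinct rational
points
\[
P_0,P_1,\ldots,P_N,\qquad N=(t+6)\gamma+1.
\]
Let $V_j$ be the $F_p$-space of functions on the curve that are regular outside
$P_0$ and have a pole of order at most $j$ at $P_0$. We use three standard
facts~\cite{St}. First, $V_iV_j\subseteq V_{i+j}$. Second, a nonzero function
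in $V_j$ has at most $j$ zeros. Third, by the Riemann--Roch theorem,
\begin{equation}
\dim V_j=j+1-\gamma\quad\mbox{for }j\geq2\gamma-1. \label{RR}
\end{equation}

Our locators are $R$-tuples of functions. Assign to each $x\in V_{t\gamma}^R$
the sequence of colors
\[
\bigl(\chi(x(P_1)),\ldots,\chi(x(P_N))\bigr).
\]
There are at most $p^{RN/t}\leq p^{2R\gamma}$ such sequences. Let $S$ be a
largest set of tuples with the same sequence. By~(\ref{RR}),
\begin{equation}
|S|\geq p^{(t-3)R\gamma}. \label{S_size}
\end{equation}
The next lemma says that the columns $(1,x)$, $x\in S$, define an $F_p$-linear
code of distance at least $4$ over the alphabet $V_{2\gamma}$. The size of this
alphabet grows as a power of the length.

\claim{Lemma}{Distance_four} Let $x_1,\ldots,x_w\in S$ be distinct, where
$1\leq w\leq3$. No nonzero functions $\xi_1,\ldots,\xi_w\in V_{2\gamma}$
satisfy
\begin{equation}
\sum_{i=1}^w\xi_i=0,\qquad\sum_{i=1}^w\xi_ix_i=0. \label{Relation}
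\end{equation}

\pf For $w=1$ the first equation fails. For $w=2$ the equations give $x_1=x_2$.
Let $w=3$, and let $y\in V_{t\gamma}$ be a nonzero coordinate of $x_2-x_1$. The
function $\xi_1\xi_2\xi_3y$ is nonzero and lies in $V_{N-1}$. Hence it does not
vanish at some $P\in\{P_1,\ldots,P_N\}$. Evaluating~(\ref{Relation}) at $P$, we
get
\[
x_3(P)-x_1(P)=\lambda\bigl(x_2(P)-x_1(P)\bigr),\quad
\lambda=-\frac{\xi_2(P)}{\xi_3(P)}.
\]
Here $\lambda\neq0$, and $\lambda\neq1$ because $\xi_1(P)\neq0$. Also,
$x_1(P)\neq x_2(P)$. So the three points $x_i(P)$ are distinct and collinear.
They have the same color by the choice of $S$, which is a contradiction. \done

\claim{Theorem}{Code_family} If $2\leq r\leq p^{\lfloor\gamma/3\rfloor}$ and
$3\leq g\leq p^{(t-3)R\gamma}$, then
\[
Q(gr,r)\leq p^{(t+4)R\gamma}.
\]

\pf Let $l=\lfloor\gamma/3\rfloor$. Any four of the vectors
\[
(1,z,z^2,z^3)\in F_p\times F_{p^l}^3,\qquad z\in F_{p^l},
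\]
are linearly independent over $F_p$, by the Vandermonde determinant. They lie
in a space of dimension $3l+1\leq\dim V_{2\gamma}$. So we can choose
$\alpha_1,\ldots,\alpha_r\in V_{2\gamma}$ such that any four or fewer of them
are linearly independent over $F_p$. By~(\ref{S_size}), we can also choose
distinct $x_1,\ldots,x_g\in S$.

The space $V_{2\gamma}\times V_{(t+2)\gamma}^R$ has dimension
\[
M=\gamma+1+R\bigl((t+1)\gamma+1\bigr)\leq(t+4)R\gamma.
\]
Identify it with $F_{p^M}$ as an $F_p$-space, and set
\[
v_{ij}=(\alpha_j,\alpha_jx_i)\in F_{p^M}.
\]
The $j$-th column of group $i$ gets the entry $1$ in row $i$ and the entries
$v_{ij},v_{ij}^p,v_{ij}^{p^2}$ in the heavy rows.

Take $g+3$ columns that meet every group. In each group $i$, select one of
them, say column $j_i$, and subtract it from the other chosen columns of that
group. The three unselected columns now vanish in the first $g$ rows. Since the
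map $v\mapsto v^p$ is additive, the determinant of all $g+3$ columns equals, up
to sign,
\begin{equation}
\det\begin{pmatrix}
z_1&z_2&z_3\\
z_1^p&z_2^p&z_3^p\\
z_1^{p^2}&z_2^{p^2}&z_3^{p^2}
\end{pmatrix}, \label{Moore}
\end{equation}
where $z_1,z_2,z_3$ are the three differences $v_{ij}-v_{ij_i}$. This
determinant vanishes only if $z_1,z_2,z_3$ are linearly dependent over
$F_p$~\cite[Lemma~3.51]{LN}.

Consider a nontrivial $F_p$-combination of $z_1,z_2,z_3$. Collecting the terms
by groups, we write it as
\[
\sum_i(\xi_i,\xi_ix_i).
\]
The sum runs over the one, two, or three groups that carry a nonzero
coefficient. Each $\xi_i$ is a nontrivial combination of at most four of the
$\alpha_j$, so $\xi_i\neq0$. By Lemma~\ref{Distance_four}, the sum is nonzero.
Hence~(\ref{Moore}) is nonzero and the code is MR. \done

\pf[Proof of Theorem~\ref{MR}] Choose $t\geq7$ with $7/(t-3)<\varepsilon$, and
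take $p$ and $R$ as above. Put
\[
\eta=\frac{1}{4tR},\qquad
\gamma=\left\lceil\frac{\log_pn}{(t-3)R}\right\rceil.
\]
For large $n$ we have $3\leq n/r\leq p^{(t-3)R\gamma}$ and
\[
p^{\lfloor\gamma/3\rfloor}\geq p^{-1}n^{1/(3tR)}\geq n^{\eta}\geq r.
\]
Theorem~\ref{Code_family} then gives
\[
Q(n,r)\leq p^{(t+4)R}\,n^{(t+4)/(t-3)},
\]
which is at most $n^{1+\varepsilon}$ for large $n$. \done

\section{Pairs of affine lines}

\pf[Proof of Theorem~\ref{Lines}] Take a word of weight $w$, $1\leq w\leq6$,
with symbols $\xi_i=\pm1$ at the locators $u_1,\ldots,u_w$. Put $x_i=1/u_i$ and
$S_j=\sum_i\xi_ix_i^j$. By~(\ref{Ternary_matrix}),
\[
S_{-1}=S_0=S_1=S_2=0,\qquad S_3=S_1^3=0.
\]
Five consecutive power sums vanish, so the Vandermonde determinant shows that
$w=6$.

Let $f(Y)=\prod_{i=1}^6(Y-x_i)$, and define the nonzero polynomial $h$ by
\[
\frac{h(Y)}{f(Y)}=\sum_{i=1}^6\frac{\xi_i}{Y-x_i}.
\]
The expansion of this function at infinity is $\sum_{j\geq0}S_jY^{-j-1}$, so
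$\deg h\leq1$. Its value at $0$ is $-S_{-1}=0$. Therefore
\begin{equation}
h(Y)=sY,\qquad s\neq0. \label{Numerator}
\end{equation}
Since $S_0=0$, the number of symbols equal to $+1$ is $0$, $3$, or~$6$.

Suppose first that all symbols are equal. After a change of sign they are all
$+1$, and then $h=f'$. Computing $\prod_if'(x_i)$ in two ways, we get
\[
-\prod_{i<j}(x_i-x_j)^2=s^6x_1\cdots x_6.
\]
The right hand side is a nonzero square by the assumption on $X$. So $-1$ is a
square in $F_{3^m}$, which is false for odd $m$.

Hence three symbols are $+1$ and three are $-1$. Let
\begin{align*}
f_1&=Y^3+a_1Y^2+b_1Y+e_1,\\
f_2&=Y^3+a_2Y^2+b_2Y+e_2
\end{align*}
have the corresponding two triples of the $x_i$ as roots. Then
$h=f_1'f_2-f_1f_2'$. In characteristic $3$, this reads
\begin{align*}
h={}&2(a_1-a_2)Y^4+(b_1-b_2)Y^3+(a_1b_2-a_2b_1)Y^2\\
&+2(a_1e_2-a_2e_1)Y+(b_1e_2-b_2e_1).
\end{align*}
Comparison with~(\ref{Numerator}) gives $a_1=a_2$, $b_1=b_2$, and
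$b_1(e_2-e_1)=0$. As $f_1\neq f_2$, we have $e_1\neq e_2$, and so $b_1=b_2=0$.

Let $x_1,x_2,x_3$ be the roots of $f_1$. Then
\[
0=b_1=x_1x_2x_3(u_1+u_2+u_3).
\]
Thus $\ell=\{u_1,u_2,u_3\}$ is a line, and $\phi(\ell)=-a_1$. In the same way,
the other three locators form a line $\ell'$ with
$\phi(\ell')=-a_2=\phi(\ell)$. \done

\section{Partitions into caps}

We first introduce some notation. Let $\lambda\in F_p\setminus\{0,1\}$. Points
$x,y,z\in F_p^m$ form a \textit{$\lambda$-triple} if
\[
z-x=\lambda(y-x).
\]
Either the three points coincide, and we call the triple \textit{trivial}, or
they are all distinct. A set is a cap exactly when it has no nontrivial
$\lambda$-triple for any $\lambda$.

For $\Lambda\subseteq F_p\setminus\{0,1\}$, call a coloring of $F_p^m$
\textit{$\Lambda$-proper} if no nontrivial $\lambda$-triple with
$\lambda\in\Lambda$ is monochromatic. Let $\nu_m(\Lambda)$ be the least number
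of colors in such a coloring. A product of $\Lambda$-proper colorings is
$\Lambda$-proper, so $\nu_{m+m'}\leq\nu_m\nu_{m'}$. By Fekete's lemma we may
define
\begin{equation}
\sigma(\Lambda)=\lim_{m\rightarrow\infty}\frac{\log_p\nu_m(\Lambda)}{m}
=\inf_m\frac{\log_p\nu_m(\Lambda)}{m}. \label{Sigma}
\end{equation}

The first lemma adapts the method of~\cite{GKV}. It lets us treat the ratios
one at a time.

\claim{Lemma}{Chain}
$\sigma(\Lambda_1\cup\Lambda_2)\leq\max(\sigma(\Lambda_1),\sigma(\Lambda_2))$.

\pf Let $\nu=\max(\nu_m(\Lambda_1),\nu_m(\Lambda_2))$. For $i=1,2$, take a
$\Lambda_i$-proper coloring $\chi_i$ of $F_p^m$ whose colors are residues
modulo $\nu$. Color a point $(x_1,\ldots,x_L)\in(F_p^m)^L$ by the $L+1$ residues
\begin{gather*}
\chi_1(x_1),\quad\chi_2(x_1)+\chi_1(x_2),\quad\ldots,\\
\chi_2(x_{L-1})+\chi_1(x_L),\quad\chi_2(x_L).
\end{gather*}
Suppose that $(x,y,z)$ is a nontrivial monochromatic $\lambda$-triple. Each
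block $(x_j,y_j,z_j)$ is a $\lambda$-triple as well.

If $\lambda\in\Lambda_1$, let $j$ be the first nontrivial block. The three
points agree in all earlier blocks, so the $j$-th residue shows that
$\chi_1(x_j)=\chi_1(y_j)=\chi_1(z_j)$. If $\lambda\in\Lambda_2$, let $j$ be the
last nontrivial block. Then the $(j+1)$-st residue shows that
$\chi_2(x_j)=\chi_2(y_j)=\chi_2(z_j)$. Both conclusions are impossible.

Hence $\nu_{mL}(\Lambda_1\cup\Lambda_2)\leq\nu^{L+1}$. It remains to let $L$,
and then $m$, tend to infinity. \done

To treat a single ratio, we replace it by a real number. For a finite set
$\mathcal A\subset\mathbb Z[T]$, put
\[
\mathcal B=\{c-a-T(b-a):\ a,b,c\in\mathcal A\},
\]
and let $\mathcal B(\lambda)\subseteq F_p$ be the set of values of these
polynomials at $\lambda$. Let $0<\varepsilon<1$ and
$\mu\in\mathbb R\setminus\{0,1\}$. We call $(\mathcal A,\mu)$ an
\textit{$\varepsilon$-model} of $\lambda$ if
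\begin{itemize}
\item[(i)] the members of $\mathcal A$ take distinct values at $\mu$;
\item[(ii)] every $B\in\mathcal B$ with $B(\lambda)=0$ satisfies $B(\mu)=0$;
\item[(iii)] $|\mathcal A|>|\mathcal B(\lambda)|^{1-\varepsilon}$.
\end{itemize}

\claim{Lemma}{Sphere} If $\lambda$ has an $\varepsilon$-model, then
$\sigma(\{\lambda\})\leq\varepsilon$.

\pf Put $\beta=|\mathcal B(\lambda)|$. We have $|\mathcal A|\geq2$ by~(iii),
and $\mathcal B$ contains all differences of members of $\mathcal A$. So (i)
and~(ii) give $\beta\geq2$. Given $m$, let $s$ be the largest integer with
$\beta^s\leq p^m$. A random linear map $U:F_p^s\rightarrow F_p^m$ sends a given
nonzero vector to $0$ with probability $p^{-m}$. We can therefore fix a map $U$
whose kernel contains none of the $\beta^s-1$ nonzero vectors of
$\mathcal B(\lambda)^s$.

Classify the words of $\mathcal A^s$ by the number of occurrences of each
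letter, and let $\mathcal S$ be a largest class. By~(iii),
\begin{equation}
|\mathcal S|\geq\frac{|\mathcal A|^s}{(s+1)^{|\mathcal A|}}
\geq p^{(1-\varepsilon)m-o(m)}. \label{Class_size}
\end{equation}
For $\mathbf a\in\mathcal S$, the points $\mathbf a(\mu)\in\mathbb R^s$ all
have the same Euclidean norm.

Let $\mathbf a,\mathbf b,\mathbf c\in\mathcal S$, and suppose that
$U\mathbf a(\lambda)$, $U\mathbf b(\lambda)$, $U\mathbf c(\lambda)$ form a
$\lambda$-triple. By the choice of $U$, every coordinate of
$\mathbf c-\mathbf a-T(\mathbf b-\mathbf a)$ vanishes at $\lambda$. By~(ii),
\[
\mathbf c(\mu)-\mathbf a(\mu)=\mu\bigl(\mathbf b(\mu)-\mathbf a(\mu)\bigr).
\]
Since $\mu\neq0,1$ and a real line meets a sphere at most twice, the three
points coincide. By~(i), $\mathbf a=\mathbf b=\mathbf c$.

The case $\mathbf b=\mathbf a$ of this argument shows that the map
$\mathbf a\mapsto U\mathbf a(\lambda)$ is injective on $\mathcal S$. Its image
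$D$ thus obeys the bound~(\ref{Class_size}) and has no nontrivial
$\lambda$-triple. Finally, $\lfloor p^m|D|^{-1}\ln p^m\rfloor+1$ random
translates of $D$ leave fewer than one point uncovered on average. So
$p^{\varepsilon m+o(m)}$ translates cover $F_p^m$, and we color each point by
the first translate that contains it. \done

\claim{Lemma}{Primes} For every $0<\varepsilon<1$ there are infinitely many
primes $p$ such that each $\lambda\in F_p\setminus\{0,1\}$ has an
$\varepsilon$-model.

\pf Let $\mathcal A_{k,H}$ consist of the $H^k$ polynomials of degree less than
$k$ with coefficients in $\{0,\ldots,H-1\}$. The members of the corresponding
set $\mathcal B_{k,H}$ have degree at most $k$ and coefficients less than $2H$
in absolute value. Choose first $k$ and then $H$ so large that
\begin{equation}
H^k>(4H)^{(k+1)(1-\varepsilon)}. \label{kH}
\end{equation}
Let $\mathcal F$ be the finite set of nonconstant irreducible factors, in
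$\mathbb Z[T]$, of the nonzero members of $\mathcal B_{k,H}$.

Consider $f\in\mathcal F$. Let $e$ be its degree, $f_e$ its leading
coefficient, and $\|f\|$ the largest absolute value of its coefficients. Choose
$H_f$ so large that
\begin{equation}
H_f>(8\|f\|H_f)^{1-\varepsilon}. \label{Hf}
\end{equation}
For $B\in\mathcal B_{e,H_f}$, let $B_e$ be the coefficient of $T^e$, and put
\[
\tilde B=f_eB-B_ef.
\]
This polynomial has degree less than $e$ and coefficients less than
$4\|f\|H_f$ in absolute value. If $\tilde B\neq0$, then it is coprime to $f$
over $\mathbb Q$, so some nonzero integer is a $\mathbb Z[T]$-combination of
$f$ and $\tilde B$. Hence for all large $p$, the polynomials $f$ and $\tilde B$
have no common root in $F_p$.

Let $E\subset\mathbb C$ be the splitting field of the product of all
$f\in\mathcal F$. By Chebotarev's theorem~\cite{SL}, there are infinitely many
primes $p$ whose Frobenius class in $\mathrm{Gal}(E/\mathbb Q)$ contains
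complex conjugation. Take any such $p>2H$ that divides no leading coefficient
or discriminant of a member of $\mathcal F$, and that is large enough for the
finitely many pairs $(f,\tilde B)$ above. The number of roots of
$f\in\mathcal F$ in $F_p$ equals the number of its complex roots fixed by a
Frobenius element. So if $f$ has a root in $F_p$, then it has a real root.

Now let $\lambda\in F_p\setminus\{0,1\}$. There are two cases.

\textit{No member of $\mathcal F$ vanishes at $\lambda$.} A nonzero
$B\in\mathcal B_{k,H}$ is a product of members of $\mathcal F$ and a nonzero
integer of absolute value less than $p$. So $B(\lambda)\neq0$. Take
$\mathcal A=\mathcal A_{k,H}$ and any real transcendental $\mu$. Then (i)
and~(ii) hold, and (iii) follows from~(\ref{kH}).

\textit{Some $f\in\mathcal F$ vanishes at $\lambda$.} Take
$\mathcal A=\mathcal A_{e,H_f}$, and let $\mu$ be a real root of $f$. If $\mu$
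were $0$ or $1$, then $f$ would be $\pm T$ or $\pm(T-1)$, contrary to
$\lambda\neq0,1$. Condition~(i) holds because $\mu$ has degree $e$ over
$\mathbb Q$. For $B\in\mathcal B_{e,H_f}$ we have
\[
\tilde B(\lambda)=f_eB(\lambda),\qquad\tilde B(\mu)=f_eB(\mu).
\]
If $B(\lambda)=0$, then $\lambda$ is a common root of $f$ and $\tilde B$. This
forces $\tilde B=0$, and so $B(\mu)=0$, which is~(ii). Finally, $B(\lambda)$ is
determined by $\tilde B$, so $|\mathcal B(\lambda)|\leq(8\|f\|H_f)^e$. Thus
(iii) follows from~(\ref{Hf}). \done

\pf[Proof of Theorem~\ref{Caps}] We may assume $\delta<1$. Take a prime $p$
from Lemma~\ref{Primes} with $\varepsilon=\delta/2$. By Lemma~\ref{Sphere},
$\sigma(\{\lambda\})\leq\delta/2$ for every $\lambda\neq0,1$. Repeated use of
Lemma~\ref{Chain} gives $\sigma(F_p\setminus\{0,1\})\leq\delta/2$.
By~(\ref{Sigma}), the required coloring exists for all large $R$. \done

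\section{Conclusion}

We have shown that ternary BCH codes are not asymptotically optimal for
correcting three errors, even among linear codes. We have also found the exact
range of group sizes for which MR codes with one local parity, three heavy
parities, and at least three groups exist over fields of almost linear size.
Both results are asymptotic. In particular, the characteristic in
Theorem~\ref{MR} is a very large prime that depends on $\varepsilon$, and
$\eta$ is very small.

We do not know whether $c(3,7)=3$. Larger caps alone cannot prove it, since
by~\cite{EG} the coefficient in~(\ref{New_bound}) always exceeds $3.24$. Our
bounds also do not determine the exponent of $Q(n,r)$ when $r$ is a small fixed
power of $n$. For large $q$ and $d$, the known bounds on $c(q,d)$ still differ
by a factor close to two.

\end{document}
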